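\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prob}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\tX}{\widetilde X}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\heading}[1]{\medskip\textbf{\textsf{#1}}}

\title[Chern numbers of aspherical varieties]{The sharp signature inequality for aspherical K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

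\begin{document}

\begin{abstract}
We prove that every aspherical compact K\"ahler surface satisfies $c_1^2\ge c_2$. Hence its Euler characteristic is at least three times the absolute value of its signature, and the constant three is optimal. We deduce this from a result on varieties with large fundamental group: if the second Segre class of the cotangent bundle has negative degree, then there is a nontrivial self-correspondence which fixes a divisor and acts trivially on the fundamental group. No assumption on curvature or residual finiteness is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are complex. A connected manifold is \emph{aspherical} if its universal covering is contractible.

\heading{Signatures of aspherical surfaces.}
Let $X$ be a closed oriented aspherical $4$-manifold, with Euler characteristic $e(X)$ and signature $\sigma(X)$. The Singer conjecture on $L^2$-Betti numbers predicts that $e(X)\ge|\sigma(X)|$ (see \cite[Chapter 11]{Lu}). This is known as the Gromov--L\"uck inequality. For K\"ahler surfaces it holds with room to spare, which leads to the following problem (cf.\ \cite{ADL}).

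\begin{prob}[Sharp Gromov--L\"uck inequality]\label{prob}
Find the largest number $c$ such that $e(X)\ge c|\sigma(X)|$ for every aspherical compact K\"ahler surface $X$.
\end{prob}

Recall that $e=c_2$ and $3\sigma=c_1^2-2c_2$. Ball quotients have $e=3\sigma>0$, so $c\le 3$. Surfaces of positive signature are dealt with by the Bogomolov--Miyaoka--Yau inequality, so the problem is to bound $c_1^2/c_2$ from below. We show that $c=3$.

\begin{thm}\label{t-main}
Let $X$ be an aspherical compact K\"ahler surface. Then $c_1^2(X)\ge c_2(X)$, or equivalently $K_X^2\ge 6\chi(\cO_X)$. Consequently
$$
e(X)\ge 3|\sigma(X)|.
$$
\end{thm}

The proof is completed in Section 6. The earlier results known to us are as follows:

$\bullet$ $c\ge 1$, by Johnson and Kotschick \cite{JK};

$\bullet$ $c\ge 9/5$, by Albanese, Di Cerbo and Lombardi \cite{ADL}, who also relate the problem to Reid's conjecture on surfaces with $K_X^2<4\chi(\cO_X)$; the statement of that conjecture gives $c\ge 2$;

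$\bullet$ $c_1^2\ge c_2$ when the cotangent bundle is nef \cite{DPS}, for instance when $X$ is covered by a bounded domain \cite{Kr}.

The approach to the Singer--Hopf conjecture proposed in \cite{LMW} predicts that aspherical projective manifolds have nef cotangent bundle. Theorem \ref{t-main} establishes the numerical consequence of this prediction for surfaces, but not nefness itself. We also do not decide whether an aspherical K\"ahler surface can have negative signature; the optimality of $c=3$ comes from ball quotients.

There is a version of the theorem in every dimension.

\begin{thm}\label{t-higher}
Let $X$ be an aspherical smooth projective variety of dimension $n\ge 2$ whose universal covering carries a nonzero $L^2$ holomorphic $n$-form. Then
$$
(c_1^2(X)-c_2(X))\cdot A_1\cdots A_{n-2}\ge 0
$$
for all ample divisors $A_1,\dots,A_{n-2}$.
\end{thm}

Such a form exists if $\pi_1(X)$ is word hyperbolic \cite{Gr91}, and also if $X$ is of general type and $n\le 3$ (Lemma \ref{l-forms}). Thus an aspherical threefold of general type satisfies $K_X^3\ge 24\chi(X,K_X)$.

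\heading{Varieties with large fundamental group.}
A double cover of an abelian surface, branched along a smooth ample curve, has $K_X^2=4\chi(\cO_X)$, and its universal covering contains no compact curve. So largeness of the fundamental group cannot by itself give a constant better than $2$. What goes wrong in this example is the covering involution, and we will show that something of this kind is the only obstruction.

\begin{defn}\label{d-corr}
Let $X$ be a smooth projective variety of dimension $n$, and let $\tX\to X$ be a connected unramified Galois covering with group $\Gamma$. We call it \emph{large} if $\tX$ contains no compact analytic subset of positive dimension. Put
$$
W=(\tX\times\tX)/\Gamma,
$$
where $\Gamma$ acts diagonally, and let $\Delta\simeq X$ be the image of the diagonal. A \emph{compact correspondence} is an irreducible compact analytic subset of $W$ of dimension $n$.
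\end{defn}

\begin{thm}\label{t-large}
Let $X$ be a smooth projective variety of dimension $n\ge2$. Assume that
\begin{itemize}
\item[(i)] $\tX\to X$ is a large covering, and
\item[(ii)] $(c_1^2(X)-c_2(X))\cdot A_1\cdots A_{n-2}<0$ for some ample divisors $A_i$.
\end{itemize}
Then there is a compact correspondence $V\neq\Delta$ with $\dim(V\cap\Delta)=n-1$.
\end{thm}

For surfaces, (ii) says that $K_X^2<6\chi(\cO_X)$. We do not know whether $V$ always comes from a ramified cover of another variety by $X$. It does in the following situation.

\begin{thm}\label{t-npc}
Let $X$ be a smooth projective variety satisfying condition {\rm(ii)} above. Let $f\colon X\to Y$ be a holomorphic map with finite fibres to a complete K\"ahler manifold of nonpositive sectional curvature. Then $X\to f(X)$ has degree at least two.
\end{thm}

For example, a surface whose Albanese map is finite and birational onto its image has $K_X^2\ge 6\chi(\cO_X)$. Equality holds for smooth ample divisors in abelian threefolds. This should be compared with the Severi inequality $K_X^2\ge4\chi(\cO_X)$ for minimal surfaces of maximal Albanese dimension \cite{Pa}, and with the bound $K_X^2\ge 5\chi(\cO_X)$ of \cite{BPS} when the Albanese map is birational onto its image. Those two results do not require finiteness.

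\heading{Rigidity of aspherical varieties.}
Asphericity enters through the next result.

\begin{thm}\label{t-rigid}
Let $X$ be an aspherical smooth projective variety of dimension $n\ge 1$ whose universal covering $\tX$ carries a nonzero $L^2$ holomorphic $n$-form. Then $\Delta$ is the only compact correspondence for $\tX\to X$. In particular, two homotopic surjective holomorphic maps from a connected compact complex manifold to $X$ are equal.
\end{thm}

\heading{Plan of the paper.}
Section 2 collects the results we quote. In Section 3, we construct singular metrics on $W$ whose singular set is compact, and prove a vanishing theorem for them. In Section 4, we apply this to the infinitesimal neighbourhoods of $\Delta$. Section 5, which does not depend on Sections 3 and 4, treats compact correspondences of aspherical varieties. The theorems above are deduced in Section 6.

\heading{Outline of the proof of Theorem \ref{t-main}.}
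Let $I$ be the ideal of $\Delta$ in $W$. The graded pieces of $\cO_W/I^j$ are the symmetric powers of $\Omega_X$. So for a fixed line bundle $M$, the Riemann--Roch computation used by Bogomolov \cite{Bo} gives
$$
\chi(M\otimes\cO_W/I^j)=\frac{c_1^2-c_2}{24}\,j^4+O(j^3).
$$
It is therefore enough to find one $M$ for which $H^1$ vanishes for every $j$.

Since $W\to X\times X$ has infinite degree, a fixed positive line bundle has an infinite-dimensional space of $L^2$ sections on $W$. Vanishing along $\Delta$ to a given order imposes only finitely many conditions on them. This comparison is the one used by Napier and Ramachandran \cite{NR} to prove weak Lefschetz theorems. We observe that the resulting linear system has a compact base locus. The $L^2$ estimates then give vanishing on its non-klt scheme, and Miyaoka's generic semipositivity theorem lets us pass from that scheme to $\cO_W/I^j$. The last step can fail only if another compact surface meets $\Delta$ along a curve.

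When $X$ is aspherical, a compact correspondence preserves every $L^2$ holomorphic $2$-form on $\tX$. The map defined by these forms has compact fibres, an idea which goes back to Gromov \cite{Gr91} (see also \cite{Ko}). Hence the compact correspondences make up a finite equivalence relation. A degree argument, in the spirit of Borel's theorem on finite group actions on aspherical manifolds \cite{CR}, shows that this relation is trivial.

\section{Preliminaries}

\heading{Notation and conventions.}
Coverings are unramified. We write line bundles additively, and use the same symbol for a bundle and its pullback to a covering. Smooth metrics on a covering of a compact manifold are always pulled back from that manifold. In particular, such a covering is complete, and its $L^2$ spaces do not depend on the chosen metrics.

The mean value inequality gives constants $C,r>0$ such that
$$
|s(w)|^2\le C\int_{B(w,r)}|s|^2
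$$
for every point $w$ of the covering and every holomorphic section $s$ of a given pulled back bundle. So an $L^2$ holomorphic section tends to zero at infinity. If the covering is Galois with group $\Gamma$, then for every compact subset $Q$ we also get
\begin{equation}\label{e-mean}
\sum_{\gamma\in\Gamma}\ \sup_{\gamma Q}|s|^2\le C_Q\|s\|^2 .
\end{equation}

A function is \emph{quasi-psh} if it is locally the sum of a smooth function and a plurisubharmonic function not identically $-\infty$. Its multiplier ideal $\cJ(\varphi)$ consists of the holomorphic germs $f$ for which $|f|^2e^{-\varphi}$ is locally integrable. This ideal is coherent \cite[Chapter 5]{De12}.

\heading{Results we quote.}

\begin{thm}[{\cite[Th\'eor\`eme 5.1]{De82}}]\label{t-L2}
Let $(T,\theta)$ be a complete K\"ahler manifold of dimension $N$. Let $(L,h)$ be a smooth hermitian line bundle with curvature $\Theta_h$, and let $\varphi$ be a quasi-psh function with $\Theta_h+\ddb\varphi\ge\epsilon\theta$ for some $\epsilon>0$. Let $g$ be a $\db$-closed $L$-valued $(N,i)$-form with $i\ge1$ and $\int|g|^2e^{-\varphi}<\infty$. Then $g=\db u$ for some $u$ with
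$$
\int|u|^2e^{-\varphi}\le\frac1\epsilon\int|g|^2e^{-\varphi}.
$$
\end{thm}

\begin{thm}[{\cite[Corollary 8.6]{Mi}}]\label{t-miyaoka}
Let $X$ be a smooth projective variety of dimension $n$ which is not uniruled, and let $A_1,\dots,A_{n-1}$ be ample divisors. Then there are very ample multiples $m_iA_i$ such that $\Omega_X|_C$ is nef, where $C$ is the intersection of general members of the $|m_iA_i|$.
\end{thm}

\begin{lem}\label{l-forms}
Let $X$ be an aspherical smooth projective variety of general type of dimension $n\in\{2,3\}$. Then its universal covering carries a nonzero $L^2$ holomorphic $n$-form.
\end{lem}
\begin{proof}
As $\pi_2(X)=0$, there is no rational curve on $X$, so $K_X$ is ample. Yau's inequality \cite{Ya} gives $c_2\cdot K_X^{n-2}>0$. Now $\chi(X,K_X)$ equals $(c_1^2+c_2)/12$ if $n=2$ and $K_X\cdot c_2/24$ if $n=3$, so it is positive.

By Atiyah's index theorem \cite{At}, $\chi(X,K_X)=\sum(-1)^ih^{n,i}_{(2)}$, where $h^{p,q}_{(2)}$ is the von Neumann dimension of the space of $L^2$ harmonic $(p,q)$-forms on the universal covering. By duality, $h^{n,2}_{(2)}=h^{0,n-2}_{(2)}$, which is at most the $L^2$-Betti number $b^{(2)}_{n-2}$.

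We have $b_0^{(2)}=0$ because $\pi_1(X)$ is infinite. By a theorem of Gromov \cite{Gr89}, \cite[Chapter 4]{ABCKT}, a K\"ahler group with $b_1^{(2)}\ne0$ is commensurable, up to finite kernels, with a surface group. Since $\pi_1(X)$ is torsion free of cohomological dimension $2n>2$, we get $b_1^{(2)}=0$. Therefore $h^{n,0}_{(2)}\ge\chi(X,K_X)>0$.
\end{proof}

\heading{The manifold $W$.}
In the setting of Definition \ref{d-corr}, write
$$
q=(p_1,p_2)\colon W\to X\times X
$$
for the natural map. It is a connected covering, usually not Galois, and $\Delta$ is a connected component of the preimage of the diagonal. Each $p_i$ is a fibre bundle with fibre $\tX$.

\begin{lem}\label{l-finite}
$(1)$ The universal covering of an aspherical smooth projective variety is large.

$(2)$ If $\tX\to X$ is large, then $W$ is not compact, and every compact analytic subset of $W$ is projective and finite over $X$ under both $p_1$ and $p_2$. In particular, it has dimension at most $n$.
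\end{lem}
\begin{proof}
A K\"ahler form on a contractible manifold is exact, which gives (1). In (2), a compact analytic subset meets each fibre $\tX$ of $p_i$ in a compact analytic set, hence in a finite set. A compact complex space which is finite over a projective variety is projective.
\end{proof}

\section{Singular metrics with compact singular set}

In this section, $q\colon T\to Y$ is a connected covering of infinite degree of a smooth projective variety of dimension $N$. We first show that a single line bundle can be made arbitrarily singular along a compact submanifold of $T$, without creating singularities near infinity.

\begin{lem}\label{l-peak}
There are an ample line bundle $H$ on $Y$ and a constant $C$ with the following property. For every $w\in T$ there is a holomorphic section $s$ of $H$ on $T$ with $|s(w)|=1$ and $\|s\|_{L^2}\le C$.
\end{lem}
\begin{proof}
Let $A$ be an ample line bundle on $Y$ with a metric of positive curvature $\theta$. Since $Y$ is compact, each $w$ is the centre of a coordinate ball $\{|z|<1\}$ on which $\theta$ is comparable to the Euclidean metric, with constants independent of $w$. Fix a cutoff function $0\le\kappa\le1$, compactly supported in the ball and equal to $1$ near the origin. Put $\psi=N\kappa\log|z|^2\le0$, extended by zero. Then $\ddb\psi\ge-C_1\theta$ with $C_1$ independent of $w$.

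Choose $m\ge C_1+1$ such that $H=K_Y+mA$ is ample. On the ball, choose a holomorphic section $e$ of $H$ with $|e(w)|=1$ and with $|e|$ bounded on the support of $\kappa$ independently of $w$. By Theorem \ref{t-L2}, we can solve $\db u=\db(\kappa e)$ with $\int|u|^2e^{-\psi}$ bounded independently of $w$. Near $w$, the section $u$ is holomorphic and $e^{-\psi}=|z|^{-2N}$, so $u(w)=0$. Take $s=\kappa e-u$.
\end{proof}

\begin{prop}\label{p-weight}
Let $H$ be as in Lemma \ref{l-peak}, with a smooth metric $h$ of positive curvature. Let $D\subset T$ be a compact complex submanifold and $k$ a natural number. Then there are a compact analytic set $B\supset D$ and a quasi-psh function $\varphi$ on $T$ such that
\begin{itemize}
\item[(i)] $\Theta_h+\ddb\varphi\ge0$,
\item[(ii)] $\varphi$ is bounded above on $T$, and locally bounded on $T\setminus B$, and
\item[(iii)] $e^{\varphi}=O(\dist(\cdot,D)^{2k})$ near $D$.
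\end{itemize}
\end{prop}
\begin{proof}
Let $\cH$ be the Hilbert space of $L^2$ holomorphic sections of $H$ on $T$. Let $\cH_k$ be the kernel of the restriction map
$$
\cH\to H^0(T,H\otimes\cO_T/I_D^k).
$$
It is closed, and it has finite codimension because $D$ is compact. Let $B$ be the common zero set of the elements of $\cH_k$. This is a closed analytic set containing $D$.

We show that $B$ is compact. Let $e_1,\dots,e_l$ be an orthonormal basis of $\cH_k^\perp$. Given $w\in B$, take $s$ as in Lemma \ref{l-peak}. The component of $s$ in $\cH_k$ vanishes at $w$, hence
$$
1=|s(w)|^2\le C^2\sum_{i=1}^l|e_i(w)|^2.
$$
The right hand side tends to zero at infinity. So $B$ is compact, and in particular $\cH_k\ne0$.

Let $(s_\nu)$ be an orthonormal basis of $\cH_k$, and define $\varphi$ by
$$
e^{\varphi(w)}=\sum_\nu|s_\nu(w)|_h^2=\sup\{|s(w)|_h^2\mid s\in\cH_k,\ \|s\|\le1\}.
$$
The series converges locally uniformly. The first expression gives (i) and the local boundedness off $B$. The second gives the upper bound by the mean value inequality, and (iii) by the Cauchy estimates.
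\end{proof}

The next statement is a form of Nadel vanishing. It does not require $T$ to be pseudoconvex.

\begin{prop}\label{p-vanishing}
Let $(L,h)$ be a line bundle on $Y$ with a smooth metric of positive curvature. Let $\varphi$ be a quasi-psh function on $T$ such that

$\bullet$ $\Theta_h+\ddb\varphi\ge\epsilon\Theta_h$ for some $\epsilon>0$, and

$\bullet$ $\varphi$ is bounded above, and locally bounded outside a compact set $B$.

\noindent
Let $\Sigma$ be the compact complex subspace defined by $\cJ(\varphi)$. Then
$$
H^i(\Sigma,K_T+L)=0\quad\text{for all } i\ge1.
$$
\end{prop}
\begin{proof}
Let $\cL^i_\varphi$ be the sheaf of measurable $L$-valued $(N,i)$-forms $u$ such that $|u|^2e^{-\varphi}$ and $|\db u|^2e^{-\varphi}$ are locally integrable. Define $\cL^i\supset\cL_\varphi^i$ in the same way without the weight. As in the usual proof of Nadel's theorem \cite[Chapter 5]{De12}, the complexes $\cL^\bullet_\varphi$ and $\cL^\bullet$ are resolutions of $(K_T+L)\otimes\cJ(\varphi)$ and of $K_T+L$ by sheaves of $C^\infty$-modules. Hence $\cL^\bullet/\cL^\bullet_\varphi$ is a fine resolution of $(K_T+L)|_\Sigma$, and it is supported on $B$.

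A class in $H^i(\Sigma,K_T+L)$ is therefore represented by a global section $\alpha$ of $\cL^i$ such that $\db\alpha$ is a section of $\cL^{i+1}_\varphi$. After multiplying by a cutoff function equal to $1$ near $B$, we may assume that $\alpha$ has compact support. Then $\int|\db\alpha|^2e^{-\varphi}<\infty$, so Theorem \ref{t-L2} gives a form $\beta$ with
$$
\db\beta=\db\alpha\quad\text{and}\quad\int|\beta|^2e^{-\varphi}<\infty.
$$
Since $\varphi$ is bounded above, $\alpha-\beta$ is a $\db$-closed $L^2$ form. Applying Theorem \ref{t-L2} without the weight, we get $\alpha-\beta=\db u$ for an $L^2$ form $u$. As $\beta$ is a section of $\cL^i_\varphi$, the class is zero.
\end{proof}

\section{Infinitesimal neighbourhoods of the diagonal}

In this section, $\tX\to X$ is a large covering, $n=\dim X\ge2$, and $A_1,\dots,A_{n-2}$ are ample divisors. We prove the vanishing statement on which Theorem \ref{t-large} rests.

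A rational curve on $X$ would lift to $\tX$, so $X$ is not uniruled. Choose one more ample divisor $A_{n-1}$, and replace each $A_i$ by the multiple given by Theorem \ref{t-miyaoka}. By a \emph{general surface} $S\subset X$ we mean the intersection of general members of $|A_1|,\dots,|A_{n-2}|$. If $n=2$, then $S=X$.

Put $W_S=p_1^{-1}(S)$. This is a bundle over $S$ with fibre $\tX$, so it is a connected covering of $S\times X$ of infinite degree. It contains $\Delta_S=\Delta\cap W_S\simeq S$, whose conormal bundle is $E=\Omega_X|_S$. Let $I$ be the ideal of $\Delta_S$ in $W_S$.

Fix an ample line bundle $H$ on $X\times X$ given by Lemma \ref{l-peak} for the covering $W\to X\times X$, and put $M=K_{W_S}+2H$.

\begin{lem}\label{l-H2}
For a general surface $S$ and all $l\ge j\ge0$, we have $H^2(M\otimes I^j/I^l)=0$.
\end{lem}
\begin{proof}
It suffices to treat the graded pieces $M\otimes\Sym^iE$. On $\Delta_S\simeq S$ we have $M=K_S+K_X+2H$. So by Serre duality we must show that every map
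$$
\Sym^iE\to\cO_S(-K_X-2H)
$$
is zero. A dense subset of $S$ is covered by smooth curves $C$ such that $E|_C$ is nef. On such a curve, $\Sym^iE$ is nef and $K_X\cdot C\ge0$. The target has negative degree on $C$, so the map vanishes along $C$.
\end{proof}

\begin{prop}\label{p-H1}
Assume that $\dim(V\cap\Delta)\le n-2$ for every compact correspondence $V\ne\Delta$. Then for each $j\ge1$, a general surface $S$ satisfies
$$
H^1(M\otimes\cO_{W_S}/I^j)=0.
$$
\end{prop}
\begin{proof}
\emph{Step 1.}
Apply Proposition \ref{p-weight} to $\Delta\subset W$ with $k=j+n$, and let $\varphi$ and $B$ be the resulting function and compact set. By Lemma \ref{l-finite}, $\dim B\le n$, so $\Delta$ is an irreducible component of $B$. Let $B'$ be the union of the other components.

A component of $B'$ of dimension $n$ meets $\Delta$ in dimension at most $n-2$, by assumption. The same holds for a component of smaller dimension, since it is not contained in $\Delta$. So for general $S$ the set
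$$
F=B'\cap\Delta_S
$$
is finite. Fix such an $S$, for which Lemma \ref{l-H2} also holds.

\medskip
\emph{Step 2.}
Since $W_S$ is connected and not compact, $\varphi|_{W_S}$ is quasi-psh. Let $\cJ$ be its multiplier ideal and $\Sigma\subset W_S$ the subspace it defines. Then $\Sigma$ is supported in $B\cap W_S$, so it is finite over $S$. Thus $\Sigma$ is projective of dimension at most $2$. By Proposition \ref{p-vanishing} with $L=2H$,
\begin{equation}\label{e-sigma}
H^1(\Sigma,M)=H^2(\Sigma,M)=0.
\end{equation}

Take local coordinates on $W_S$ in which $\Delta_S$ is given by $y_1=\dots=y_n=0$. If $f\in\cJ$, then $|f|^2|y|^{-2(j+n)}$ is locally integrable, so $f$ vanishes to order at least $j$ along $\Delta_S$. Hence $\cJ\subset I^j$, and there is an exact sequence
$$
0\to I^j\cO_\Sigma\to\cO_\Sigma\to\cO_{W_S}/I^j\to0.
$$
In view of \eqref{e-sigma}, it remains to show that $H^2(M\otimes I^j\cO_\Sigma)=0$. We will use that $H^2$ is right exact on coherent sheaves whose support is projective of dimension at most $2$.

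\medskip
\emph{Step 3.}
Let $\mathcal T\subset\cO_\Sigma$ be the coherent subsheaf of sections supported on $\Delta_S$, and choose $l\ge j$ with $I^l\mathcal T=0$. Consider the natural map
$$
I^l\cO_\Sigma\to\cO_\Sigma/\mathcal T.
$$
Outside $\Delta_S$ both sides equal $\cO_\Sigma$. At a point of $\Delta_S\setminus F$ we have $\mathcal T=\cO_\Sigma$, so both sides vanish. Thus the kernel and cokernel are supported on the finite set $F$, and
$$
H^2(M\otimes I^l\cO_\Sigma)\simeq H^2(M\otimes\cO_\Sigma/\mathcal T).
$$
The latter group is a quotient of $H^2(\Sigma,M)$, so it is zero.

\medskip
\emph{Step 4.}
The sheaf $I^j\cO_\Sigma/I^l\cO_\Sigma$ is a quotient of $I^j/I^l$. By Lemma \ref{l-H2},
$$
H^2(M\otimes I^j\cO_\Sigma/I^l\cO_\Sigma)=0.
$$
Together with Step 3, this gives $H^2(M\otimes I^j\cO_\Sigma)=0$.
\end{proof}

\section{Compact correspondences of aspherical varieties}

In this section, $X$ is an aspherical smooth projective variety of dimension $n\ge1$, and $\tX$ is its universal covering. The group $\Gamma=\pi_1(X)$ is torsion free, as it has finite cohomological dimension. Let $\cK$ be the Hilbert space of $L^2$ holomorphic $n$-forms on $\tX$. We assume that $\cK\ne0$.

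Consider the set of $(x,y)\in\tX\times\tX$ such that
$$
\omega(x)\otimes\omega'(y)=\omega'(x)\otimes\omega(y)\quad\text{for all }\omega,\omega'\in\cK.
$$
This says that the functionals on $\cK$ given by evaluation at $x$ and at $y$ are linearly dependent. The set is closed, analytic and $\Gamma$-invariant, so it defines a closed analytic subset $R\subset W$.

\begin{lem}\label{l-inR}
Every compact correspondence is contained in $R$.
\end{lem}
\begin{proof}
Let $V$ be a compact correspondence and $U\to V$ a resolution. Pull back the covering $\tX\times\tX\to W$ to $U$. We get a $\Gamma$-covering $\widetilde U\to U$, possibly disconnected, and two equivariant holomorphic maps $f_1,f_2\colon\widetilde U\to\tX$. Equivariant maps $\widetilde U\to\tX$ are the sections of a bundle over $U$ with contractible fibre $\tX$. So there is a smooth equivariant homotopy $G\colon\widetilde U\times[0,1]\to\tX$ from $f_1$ to $f_2$.

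Let $\omega\in\cK$. Since $\omega$ is closed,
$$
\eta:=f_2^*\omega-f_1^*\omega=d\beta,\qquad\text{where }\ \beta=\int_0^1\iota_{\partial/\partial t}G^*\omega\,dt.
$$
Choose a compact set $Q$ with $\Gamma Q=\widetilde U$, and put $Q'=G(Q\times[0,1])$. By equivariance,
$$
\sup_{\gamma Q}(|\beta|+|\eta|)\le C\sup_{\gamma Q'}|\omega|
$$
with $C$ independent of $\gamma$. So $\beta$ and $\eta$ are $L^2$, by \eqref{e-mean}.

Now $\eta\wedge\bar\eta=d(\beta\wedge\bar\eta)$, and both $\eta\wedge\bar\eta$ and $\beta\wedge\bar\eta$ are integrable. Each component of $\widetilde U$ is complete, so it has an exhausting sequence of cutoff functions whose gradients tend uniformly to zero. Stokes' theorem then gives $\int\eta\wedge\bar\eta=0$. As $\eta$ is a holomorphic form of top degree, $\eta=0$.

Thus $f_1^*\omega=f_2^*\omega$ for all $\omega\in\cK$. By Lemma \ref{l-finite}, both $f_i$ are local isomorphisms at a general point $u$, so the evaluations at $f_1(u)$ and $f_2(u)$ are linearly dependent. Since $R$ is closed, $V\subset R$.
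\end{proof}

\begin{lem}\label{l-finitely-many}
There are only finitely many compact correspondences.
\end{lem}
\begin{proof}
\emph{Step 1.}
The base ideal of $\cK$ is generated by a family of global sections of a line bundle, so it is coherent. It is nonzero and $\Gamma$-invariant, so it descends to a nonzero ideal $\mathfrak b$ on $X$. Let $X^\circ$ be the complement of its zero set. Choose a log resolution $\mu\colon X_1\to X$ of $\mathfrak b$ which is an isomorphism over $X^\circ$, and write $\mathfrak b\cO_{X_1}=\cO_{X_1}(-D)$. Put $\tX_1=X_1\times_X\tX$.

Each $\omega\in\cK$ defines a section $s_\omega$ of $\mu^*K_X-D$ on $\tX_1$, and these sections have no common zero. Choose a compact set $Q$ with $\Gamma Q=\tX_1$. Locally, $s_\omega$ is the pullback of the coefficient of $\omega$ divided by a fixed monomial. The maximum principle on polydiscs therefore gives a compact set $Q'\subset\tX$ and a constant $C$ with
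$$
\sup_{\gamma Q}|s_\omega|\le C\sup_{\gamma Q'}|\omega|
$$
for all $\gamma$ and $\omega$. By \eqref{e-mean}, each $s_\omega$ tends to zero at infinity, and the $\Gamma$-invariant function
$$
b(x)=\sup\{|s_\omega(x)|\mid\|\omega\|\le1\}
$$
is bounded above by some $b_1$. By compactness of $Q$, there are unit vectors $\omega_1,\dots,\omega_r\in\cK$ and $b_0>0$ with $\max_i|s_{\omega_i}|\ge b_0$ on $Q$. In particular, $b\ge b_0$ everywhere.

\medskip
\emph{Step 2.}
Put $R^\circ=R\cap q^{-1}(X^\circ\times X^\circ)$. Over $X^\circ$ we identify $\tX_1$ with $\tX$. A point of $R^\circ$ is then represented by a pair $(x,y)$ with $x\in Q$. The evaluations at $x$ and $y$ are nonzero and proportional, so
$$
\frac{|s_\omega(y)|}{b(y)}=\frac{|s_\omega(x)|}{b(x)}\quad\text{for all }\omega\in\cK.
$$
Hence $\max_i|s_{\omega_i}(y)|\ge b_0^2/b_1$, which confines $y$ to a fixed compact set. So $R^\circ$ is relatively compact in $W$.

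The closure of $R^\circ$ is the union of the irreducible components of $R$ meeting $q^{-1}(X^\circ\times X^\circ)$. It is thus a compact analytic set, and has dimension at most $n$ by Lemma \ref{l-finite}. A compact correspondence lies in $R$ and dominates both factors, so it is one of the finitely many irreducible components of this closure.
\end{proof}

\begin{prop}\label{p-rigid}
The only compact correspondence is $\Delta$.
\end{prop}
\begin{proof}
\emph{Step 1.}
Let $\mathcal V$ be the union of the compact correspondences. By Lemma \ref{l-finitely-many}, it is a compact analytic set of pure dimension $n$. We claim that its preimage in $\tX\times\tX$ is an equivalence relation. It is clearly reflexive and symmetric.

Let $V_1,V_2$ be compact correspondences. The fibre product $V_1\times_XV_2$, taken over $p_2$ and $p_1$, is the set of $\Gamma$-orbits of triples $(x,y,z)$ with $(x,y)$ over $V_1$ and $(y,z)$ over $V_2$. Since $X$ is smooth, it is locally cut out by $n$ equations in $V_1\times V_2$, so each of its components has dimension at least $n$. It is also finite over $X$ by means of $x$. Therefore $(x,y,z)\mapsto(x,z)$ maps each component onto a compact correspondence. This proves transitivity.

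\medskip
\emph{Step 2.}
Let $d$ be the degree of the finite map $p_1\colon\mathcal V\to X$. The equivalence class of a general point $x\in\tX$ has $d$ elements. Sending $x$ to its class defines a holomorphic map to $\Sym^d\tX$ on the preimage of a dense Zariski open subset of $X$. Since $\mathcal V\to X$ is finite and $X$ is normal, this extends to a $\Gamma$-equivariant holomorphic map
$$
\tilde\rho\colon\tX\to\Sym^d\tX.
$$
Every $x$ lies in the support of $\tilde\rho(x)$, so the fibres of $\tilde\rho$ are finite. For general $x$, all points of its class are again general, so the fibre through $x$ is exactly its class.

The action of $\Gamma$ on $\Sym^d\tX$ is properly discontinuous. It is free because $\Gamma$ is torsion free. Let $P$ be the quotient, and $\rho\colon X\to P$ the induced map. Then $\rho$ has degree $d$ onto its image $Z$, so
$$
\rho_*[X]=d[Z]\quad\text{in }H_{2n}(P,\Z).
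$$

\medskip
\emph{Step 3.}
Since $X$ is a classifying space for $\Gamma$, the covering $\Sym^d\tX\to P$ is classified by a continuous map $\tau\colon P\to X$. Its pullback by $\rho$ is $\tX\to X$, so $\tau\circ\rho$ is homotopic to the identity. Hence $[X]=d\,\tau_*[Z]$ in $H_{2n}(X,\Z)=\Z[X]$. This forces $d=1$, that is, $\mathcal V=\Delta$.
\end{proof}

\section{Proofs of the theorems}

We now combine the results of Sections 4 and 5.

\begin{proof}[Proof of Theorem \ref{t-large}]
Suppose that there is no such $V$, and use the notation of Section 4. The number
$$
P(j)=\chi(M\otimes\cO_{W_S}/I^j)=\sum_{i=0}^{j-1}\chi(S,M\otimes\Sym^iE)
$$
does not depend on the choice of the general surface $S$. By Proposition \ref{p-H1}, $P(j)\ge0$ for every $j$.

The variety $\PP(E)$ has dimension $n+1$, and the top self-intersection of its tautological bundle is $c_1^2(E)-c_2(E)$. Since $M$ does not depend on $j$, asymptotic Riemann--Roch on $\PP(E)$ gives
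$$
P(j)=\frac{c_1^2(E)-c_2(E)}{(n+2)!}\,j^{n+2}+O(j^{n+1}).
$$
Therefore
$$
(c_1^2(X)-c_2(X))\cdot A_1\cdots A_{n-2}=c_1^2(E)-c_2(E)\ge0,
$$
contrary to (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-npc}]
Let $\tilde f\colon\tX\to\widetilde Y$ be a lift of $f$ to the universal coverings. It has discrete fibres, and $\widetilde Y$ is a contractible K\"ahler manifold, so $\tX\to X$ is large. Let $V$ be given by Theorem \ref{t-large}.

The squared distance is a smooth convex function on $\widetilde Y\times\widetilde Y$, and convex functions on a K\"ahler manifold are plurisubharmonic. So $\dist(\tilde f(x),\tilde f(y))^2$ defines a plurisubharmonic function on $W$. It is constant on the compact irreducible set $V$, and the constant is zero because $V$ meets $\Delta$. Hence $q(V)\subset X\times_YX$.

Suppose that $X\to f(X)$ has degree one. As $V$ dominates $X$, the set $q(V)$ must be the diagonal. But $\Delta$ is a connected component of the preimage of the diagonal, and $V$ meets it. So $V=\Delta$, a contradiction.
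\end{proof}

\begin{proof}[Proof of Theorem \ref{t-rigid}]
The first assertion is Proposition \ref{p-rigid}. Let $f_1,f_2\colon T\to X$ be homotopic surjective holomorphic maps. Then $(f_1,f_2)$ is homotopic to a map into the diagonal, so it lifts to a holomorphic map $T\to W$. By Lemma \ref{l-finite}, the image is a compact correspondence. It therefore equals $\Delta$, and $f_1=f_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-higher}]
The universal covering is large by Lemma \ref{l-finite}. If the inequality failed, Theorem \ref{t-large} would give a compact correspondence other than $\Delta$, contradicting Theorem \ref{t-rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Since $X$ is K\"ahler and $\pi_2(X)=0$, it contains no rational curve. By the classification of surfaces \cite{BHPV}, $X$ is minimal of Kodaira dimension $\kappa(X)\ge0$.

If $\kappa(X)=0$, then $X$ is finitely covered by a torus or a K3 surface, and the latter is not aspherical. If $\kappa(X)=1$, then every fibre of the elliptic fibration is a multiple of a smooth elliptic curve, since all other fibres have rational components. In both cases $c_1^2=c_2=0$, so $e(X)=\sigma(X)=0$.

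If $\kappa(X)=2$, then $X$ is projective, and $c_1^2\ge c_2$ by Lemma \ref{l-forms} and Theorem \ref{t-higher}. By Noether's formula, this is equivalent to $K_X^2\ge6\chi(\cO_X)$. We also have $c_1^2\le3c_2$ by \cite{Ya}. Therefore
$$
3|\sigma(X)|=|c_1^2-2c_2|\le c_2=e(X).\qedhere
$$
\end{proof}

\end{document}
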